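\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Id}{Id}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\la}{\lessapprox}

\begin{document}

\title{Non-uniqueness from rest for the Navier--Stokes equations in $L^\infty L^{3,\infty}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the incompressible Navier--Stokes equations on $\R^3$, with zero initial value and zero force, have a non-zero mild solution which stays bounded in $L^2$ and in the critical Lorentz space $L^{3,\infty}$. This solution is smooth outside a compact set of times of Hausdorff dimension less than one. Hence the adapted spaces $L^\infty L^{3,\infty}$, $\dot{\mathcal M}^{p,5}_2$ ($2<p<3$) and $\mathcal M(\dot H^{1/2,1}_{t,x}\mapsto L^2_{t,x})$ are not uniqueness classes, however small the data may be. The proof replaces a force by small pairs of vortex rings, and then does the same to the force that creates these rings.
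\end{abstract}

Picard's iteration solves the Navier--Stokes equations in many critical spaces when the initial value and the force are small. Lemari\'e-Rieusset \cite{LR} has shown how these spaces may be combined with the space of Koch and Tataru. The iteration gives uniqueness only in a small ball, and one would like to know whether small data force every solution in the space to be small. We prove that they do not, already for $L^\infty L^{3,\infty}$, the endpoint of the Serrin scale, and for data equal to zero.

\section{Mild solutions, adapted spaces and the uniqueness problem}

Let $\mathbb P$ be the Leray projection. For a tensor field $\mathbb G$ which vanishes before some initial time, we put
$$\cL\mathbb G=\int_{-\infty}^t e^{(t-s)\Delta}\mathbb P\Div\mathbb G\,ds=\cO*\mathbb G .$$
The Oseen kernel $\cO$ vanishes for $t<0$, and
\begin{equation}\label{oseen}
|\partial_t^j\nabla^k\cO(t,x)|\le C_{j,k}(\sqrt t+|x|)^{-4-k-2j}.
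\end{equation}
In particular, on a time interval of length $T$, the norm of $\cL$ on $L^\infty_{t,x}$ or on $L^1_{t,x}$ is at most $C\sqrt T$. Note also that $\cL\mathbb G$ depends only on the traceless part $\mathbb G^\circ$ of $\mathbb G$. A \emph{mild solution} with initial value $u_0$ and force $\Div\mathbb F$ is a solution of
\begin{equation}\label{ns}
u=e^{t\Delta}u_0+\cL\mathbb F-\cL(u\otimes u),\qquad t>0 .
\end{equation}

On the \emph{adapted spaces} of \cite{LR}, the operator $(u,v)\mapsto\cL(u\otimes v)$ is bounded. Examples are the Koch and Tataru space \cite{KT} and the three spaces
\begin{equation}\label{chain}
L^\infty L^{3,\infty}\subset\dot{\mathcal M}_2^{p,5}\subset\mathcal M(\dot H^{1/2,1}_{t,x}\mapsto L^2_{t,x}),\qquad 2<p<3,
\end{equation}
where the second is a parabolic Morrey space and the third is a space of pointwise multipliers. The two basic uniqueness results at the endpoint of the Serrin scale are due to Meyer \cite{MEY} and to Furioli, Lemari\'e-Rieusset and Terraneo \cite{FLT}.

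\begin{theorem}\label{known}$\ $\\
A) There is $\epsilon_0>0$ such that (\ref{ns}) has at most one solution with $\|u\|_{L^\infty L^{3,\infty}}\le\epsilon_0$.\\
B) If $\mathbb F=0$, then (\ref{ns}) has at most one solution in $\mathcal C([0,T],L^3)$.
\end{theorem}

For small data in $L^{3,\infty}$, the smallness of the solution may be replaced with an energy inequality \cite{JIA}. Part B) extends to solutions which belong to $L^mL^3$ for some $m>2$ and are continuous in $B^{-1}_{\infty,\infty}$; see \cite{MAY}.

Three kinds of counter-examples to uniqueness are close to our problem.
\begin{enumerate}
\item[a)] Convex integration gives non-uniqueness from smooth data in supercritical spaces, such as $\mathcal CH^\beta$ with small $\beta$ \cite{BV} or $L^pL^\infty$ with $p<2$ \cite{CL}. The singular times may form a set of dimension less than one \cite{BCV}.
\item[b)] Leray solutions are non-unique for some singular forces \cite{ABC}. Examples without force are given in \cite{HWY,HQSZ}. Those of \cite{HQSZ} lie in $L^\infty L^{3,\infty}$, but their initial value is singular and does not belong to $L^3$.
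\item[c)] At the level of ${\rm BMO}^{-1}$, uniqueness fails on the torus for some large data \cite{CP}, and a second solution may branch off a smooth one at an isolated singular time \cite{CDP}. It also fails, for zero data, in Besov spaces that are not contained in $L^2_{\rm loc}$ \cite{FUJ,CH}.
\end{enumerate}
These examples do not decide whether Theorem \ref{known} A) remains true when only the data are small.

\section{A solution that starts from rest}

Here is our main result.

\begin{theorem}\label{main}$\ $\\
A) With $u_0=0$ and $\mathbb F=0$, equation (\ref{ns}) has a global solution $u\ne0$ such that
$$u\in L^\infty((0,+\infty),L^{3,\infty})\cap\mathcal C_b([0,+\infty),L^2).$$
B) This solution belongs to $L^mL^3$ for every $1\le m<+\infty$ and to $L^p_{t,x}$ for some $p>3$. It is locally bounded outside a compact set $S$ of parabolic Hausdorff dimension less than $2$, which has a bounded number of points at each time. It is smooth outside a compact set of times of Hausdorff dimension less than $1$.\\
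C) Let $\bar u$ solve (\ref{ns}) on $(0,T)$ for some $u_0$ and $\mathbb F$, and let $\bar u$ be bounded on $(T',T)\times\R^3$ for some $T'<T<+\infty$. Then infinitely many solutions $u$ on $(0,T)$ have the same data and satisfy $u-\bar u\in L^\infty L^2$ and $\|u-\bar u\|_{L^\infty L^{3,\infty}}\le M_0$, where $M_0$ is an absolute constant.
\end{theorem}

\begin{corollary}$\ $\\
None of the spaces (\ref{chain}) is a uniqueness class for the data $u_0=0$, $\mathbb F=0$. On any bounded time interval, every Koch and Tataru solution shares its data with infinitely many solutions which differ from it by an element of $L^\infty(L^2\cap L^{3,\infty})$.
\end{corollary}

The solution in A) gains energy, so it is not a Leray solution. The constant $M_0$ is very large.

The idea of the proof is the following. Seen from far away, a localized flow $W$ acts on the fluid as the point stress $\iint W\otimes W\,dx\,dt$. We take a flow $W$ which is created from rest by a force, and we imitate this force with copies of $W$ of sizes $\varepsilon_j$. Each copy needs its own force, which we imitate in turn. A bound in $L^{3,\infty}$ allows only a bounded number of copies of each size at each time. A copy lasts for a time proportional to $\varepsilon_j^2$, so we need $\sum\varepsilon_j^2<1$. This is possible when $W$ is a pair of opposite vortex rings of large circulation $\Gamma$ which start very close to each other. Such a pair is cheap to create, and it separates without any force.

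Replacing a force by forces at smaller scales is Shnirelman's idea \cite{SHN}. Self-similar constructions on Cantor sets go back to Scheffer \cite{SCH}, and moving vortices are used as building blocks by Bru\`e, Colombo and Kumar \cite{BCK}.

We use a small number $\delta>0$ and a large number $\Gamma$, and we put
$$D=\Gamma^{1+\delta},\qquad\Lambda=\Gamma^{1+2\delta},\qquad B=(-1,\Lambda^2)\times\{|x|<\Lambda\}.$$
We write $N(a,b)=(a+b)\otimes(a+b)-a\otimes a$, so that
\begin{equation}\label{cocycle}
N(a,b)+N(a+b,b')=N(a,b+b').
\end{equation}
The radial projection of a vector or matrix $a$ onto the ball of radius $R$ is denoted by $[a]_R$. The constant matrix $\mathbb S$ below will be defined in Proposition \ref{flow}.

\begin{definition}$\ $\\
A \textbf{background} is a pair $(c,U)\in\R^3\times L^\infty(B)^3$ with $|c|\le\Gamma^{-1.3}$ and $|U-c|\le\Gamma^{-1.7}$. A \textbf{device} assigns to each background a bounded symmetric tensor $\Theta$, vanishing outside $B$, with the following two properties.
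\begin{itemize}
\item[(D1)] $\|\Theta\|_{L^1}\le\Gamma^{2+\delta}$ and $|\iint\Theta-\mathbb S|\le\Gamma^{1.9}$. The field $v=-\cL\Theta$ satisfies $|v|\le\Gamma^{-1.95}$ outside $B$.
\item[(D2)] There are a constant $C$ and a finite set of \emph{decision times} with this property. Let $(c,U)$ and $(c,U')$ agree before time $s$, and let $t\ge s$ be such that $(s,t)$ contains no decision time. Then $\|\Theta-\Theta'\|_\infty\le C\|U-U'\|_\infty$, both norms being taken before time $t$.
\end{itemize}
We call $v$ the \textbf{velocity} of the device, and $\mathbb E=\1_BN(U,v)-\Theta$ its \textbf{error}.
\end{definition}

Property (D2) allows us to solve systems in which $U$ is a Lipschitz function of fields of the form $\cL(\cdot)$, which in turn depend on $\Theta$. Indeed, $\cL$ has small norm on $L^\infty$ for short times, so Picard's iteration gives a unique bounded solution from one decision time to the next.

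Consider a finite set $\mathcal J$ of \emph{slots}, each with a size $\varepsilon_j\in\{2^{-1},2^{-2},\dots\}$ and a time $s_j\ge0$. To a word $\nu=j_1\dots j_k$, of length $|\nu|=k$, we attach the size $\rho_\nu=\varepsilon_{j_1}\cdots\varepsilon_{j_k}$. Given \emph{delays} $d_\nu\in[0,1]$, we define starting times by
$$T_\emptyset=-1,\qquad T_{\nu j}=T_\nu+\rho_\nu^2s_j+\rho_{\nu j}^2d_{\nu j}.$$
A \emph{$\nu$-box} is either the empty set or the product of $(T_\nu,T_\nu+\rho_\nu^2(1+\Lambda^2))$ with a ball of radius $\rho_\nu\Lambda$. We say that $\nu$ is \emph{alive} on the closure of this time interval.

\begin{theorem}\label{devices}$\ $\\
There exist $\delta<10^{-3}$, arbitrarily large $\Gamma$, a matrix $\mathbb S$ with $|\mathbb S|\ge\Gamma^{1.95}$ and a set of slots with
\begin{equation}\label{cost}
\sum_{j\in\mathcal J}\varepsilon_j^2\le\frac14
\end{equation}
for which the following holds. For every $m\ge0$ and every choice of delays, there is a device such that, for every background,
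\begin{equation}\label{tree}
\1_B|v|\le\Gamma^3\sum_{|\nu|\le m}\rho_\nu^{-1}\1_{B_\nu},\qquad|\mathbb E|\le\sum_{|\nu|=m}\rho_\nu^{-2}\1_{B_\nu}.
\end{equation}
Here $B_\nu$ is a $\nu$-box depending on the background, $B_\emptyset=B$ and $B_{\nu j}\subset B_\nu$.
\end{theorem}

We call $m$ the depth of the device. Theorem \ref{devices} is proved in the next section.

\begin{proof}[Proof of Theorem \ref{main}]$\ $\\
{\bf Choice of the delays.} Let $K=3|\mathcal J|$. We choose the delays so that the words of any given size $\rho$ start at distinct points of $K^{-1}\rho^2\mathbb Z$. We treat the words one at a time, by decreasing size.

The possible starting times of a word of size $\rho$ fill a closed interval of length $\rho^2$, which contains at least $K$ lattice points. Let us count the words $\nu j$ of size $\rho$ whose intervals meet this one. For fixed $j$, the words $\nu$ have size $\rho/\varepsilon_j$, so their starting times are at least $K^{-1}\rho^2\varepsilon_j^{-2}$ apart. The count is therefore at most $\sum_j(2K\varepsilon_j^2+1)<K$, and one lattice point is free. As a result,
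\begin{equation}\label{alive}
\text{at most $K(2+\Lambda^2)$ words of each size are alive at any time.}
\end{equation}

\noindent{\bf Approximate solutions.} For A) we take $\bar u=0$ and work for all $t>-1$. For C) we rescale and translate so that $T=\Lambda^2$ and $|\bar u|\le\Gamma^{-2}$ for $-1<t<\Lambda^2$, and we work on this interval. Let $\varpi=1+(|x|+\sqrt{t+1})/\Lambda$. We solve
$$w=\1_{B^c}v-\cL N(\bar u,\tilde w),\qquad\tilde w=[w]_{\Gamma^{-1.9}\varpi^{-4}},$$
where $v$ is the velocity of the device of depth $m$ in the background $(0,\bar u+\tilde w)$. By (D1) and (\ref{oseen}),
$$|w|\le C(\Gamma^{-1.95}+\Lambda\Gamma^{-3.8})\varpi^{-4}$$
with an absolute constant $C$. Hence $\tilde w=w$. By (\ref{cocycle}), the field $a_m=w+\1_Bv$ satisfies
\begin{equation}\label{approx}
a_m=-\cL\big(N(\bar u,a_m)-\mathbb E_m\big),\qquad\Big|\iint_B\big(N(\bar u,a_m)-\mathbb E_m\big)-\mathbb S\Big|\le2\Gamma^{1.9}.
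\end{equation}
From now on constants may depend on $\Gamma$, but not on $m$ or $\bar u$. By (\ref{cost}) and (\ref{tree}),
\begin{equation}\label{point}
|a_m|\le\varpi^{-4}+C\sum_{|\nu|\le m}\rho_\nu^{-1}\1_{B_\nu},\qquad\|\mathbb E_m\|_{L^1}\le C\sum_{|\nu|=m}\rho_\nu^3\le C4^{-m}.
\end{equation}
At a fixed time, (\ref{alive}) bounds the first sum by $C\sum_k2^k\1_{E_k}$ with $|E_k|\le C8^{-k}$. Thus $a_m$ is bounded in $L^\infty(L^2\cap L^{3,\infty})$.

\noindent{\bf The limit.} The tensors in (\ref{approx}) are bounded in $L^1$, so $(a_m)$ is relatively compact in $L^1_{\rm loc}$. By the bounds just obtained, a subsequence converges in $L^2_{t,x}$ and almost everywhere. Its limit $a$ satisfies $a=-\cL N(\bar u,a)$, and $a\ne0$ by the second part of (\ref{approx}). Therefore $u=\bar u+a$ is a second solution with the data of $\bar u$.

The size of $B$ in the original variables is as small as we wish, and C) follows. For A), we translate the time by $2$. Continuity in $L^2$ follows from the equation and from $u\otimes u\in L^\infty L^{4/3}$.

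For B), we extract a further subsequence along which every box $B_\nu$ converges. The first inequality in (\ref{point}) passes to the limit, since only finitely many words are alive at almost every time. Let $S=\bigcap_k\bigcup_{|\nu|=k}\overline{B_\nu}$. Then $u$ is locally bounded outside $S$. Near a time which is not in the projection of $S$, it is bounded on a whole slab, hence smooth.

By (\ref{c})\label{c-skip} below, the dimensions are as stated: for some $d<2$, (\ref{cost}) gives
\begin{equation}\label{c}
\sum_{|\nu|=k}\rho_\nu^d\le2^{-k}.
\end{equation}
This also gives $u\in L^p_{t,x}$ for $3<p<5-d$. For small $\rho$, each point of $S$ lies in a closed box of size between $\rho\min\varepsilon_j$ and $\rho$, so (\ref{alive}) bounds the number of points of $S$ at each time. Finally, outside a set of times of measure $C4^{-k}$ no word of length $k$ is alive, and then $\|u(t)\|_3\le Ck$. Together with the decay of $\varpi^{-4}$, this gives $u\in L^mL^3$.
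\end{proof}

\section{Replacing a force by smaller flows}

We write $a\la b$ if $a\le\Gamma^{C\delta}b$ for an absolute constant $C$ and all $\Gamma\ge\Gamma_0(\delta)$. We write $a\ll b$ if $a\la\Gamma^{-1/100}b$. Finitely many constants $C$ will occur. We fix $\delta$ after them and $\Gamma$ after $\delta$, so that $a\ll b$ implies $a\le b/100$.

For $-1\le t\le\Lambda^2$, let $\tau(t)=\max(|t|,\Gamma^{-3})$. We define functions $V,E,\varepsilon,\ell,\Phi$ of $t$ by the table below, which lists logarithms in base $\Gamma$. Between two consecutive columns these logarithms are affine in $\log\tau$, and for $t\ge\Gamma^2$ they are constant.
$$\begin{array}{l|rrrrr}
t&-1&0&\Gamma^{-4/3}&1&\Gamma^2\\ \hline
\tau&0&-3&-4/3&0&2\\
V&0&2&2&1&-1.3\\
E&0&2&2&2&-0.5\\
\varepsilon&-1.9&-3.4&-3.4&-2.6&-0.6\\
\ell&-0.8&-2.36&-2.02&-1.03&0.5\\
\Phi&0.05&1.55&-0.1&-0.65&-0.65\\ \hline
\sigma=\Gamma^2\varepsilon^3&-3.7&-8.2&-8.2&-5.8&0.2\\
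\kappa=\sigma\ell^{-3}&-1.3&-1.12&-2.14&-2.71&-1.3\\
H=\sigma\ell^{-5}&0.3&3.6&1.9&-0.65&-2.3\\
\zeta=\Gamma^{-1.9}\varepsilon^{-1}&0&1.5&1.5&0.7&-1.3
\end{array}$$
The functions $V$ and $E$ bound the speed and the energy of the basic flow. Its copies have size $\varepsilon$ and carry a stress of mass about $\sigma$. At most about one copy is placed in each parabolic cube of side $\ell$, and together they supply a mass at most about $\Phi$ per unit time.

\begin{proposition}\label{flow}$\ $\\
There are a vector field $W$ on $(-\infty,\Lambda^2]\times\R^3$, vanishing for $t\le-1$, and a symmetric tensor $F$, supported in $[-1,0]\times\{|x|\le3\}$, such that $W=\cL(F-W\otimes W)$ and:
\begin{itemize}
\item[a)] $\|W(t)\|_\infty\la V$, $\|W(t)\|_2^2\la E$ and $\|W(t)\|_{L^{1,\infty}}\la\Gamma$;
\item[b)] $|W|\la\Gamma^{-2}$ where $|x|+\sqrt{t+1}\ge D$;
\item[c)] $\|F(t)\|_\infty\la\tau^{-7/6}$ and $\|F(t)\|_1\la\tau^{-1/2}$;
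\item[d)] $\mathbb S:=\int_0^{\Lambda^2}\!\!\int W\otimes W=a\Id+\Sigma\,e_3\otimes e_3$, with $\Gamma^2\la\Sigma$ and ${\rm tr}\,\mathbb S\le C\Gamma^2$.
\end{itemize}
\end{proposition}

The flow is constructed in Section \ref{rings} for $t\ge0$ and in the Appendix for $t\le0$. By a), we also have $\int_{|x|\le2\Lambda}|W(t)|\,dx\la\Gamma$.

We shall use the following inequalities. It is enough to check each of them in the five columns of the table (in the first two columns for the terms with $F$).
\begin{gather}
\Phi\tau\ll\Gamma^2\varepsilon,\qquad\sigma\ll\Phi\ell^2,\qquad\Phi\sqrt\tau\la\Gamma^{0.35},\label{P1}\\
\Gamma\varepsilon\ll\ell\ll\sqrt\tau,\qquad(V+\zeta)\ell\ll1,\qquad H\ell\ll\zeta,\qquad H\ell\sqrt\tau\ll1,\label{P2}\\
\|F(t)\|_\infty+\Gamma^{-1.7}V\ll H,\qquad\|F(t)\|_1+\Gamma^{-0.7}+\sqrt{E\kappa\Phi}+\kappa\Phi\ll\Phi,\label{P3}\\
\varepsilon V\ll\Gamma^{-1.3},\qquad\Gamma\varepsilon^2(V^2+V\tau^{-1/2})\ll\Gamma^{-1.7}.\label{P4}
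\end{gather}
Moreover, for $t'\le t$,
\begin{equation}\label{P5}
(\sigma H)(t')\la(H^2\ell^2\tau^{3/2})(t),\qquad(\sigma\Phi/\tau)(t')\la(\kappa\Phi\tau^{1/2})(t).
\end{equation}
Indeed, the right-hand sides are at least $\Gamma^{-3.36}$, and the left-hand sides are at most $\Gamma^{-3.4}$ for $t'\le1$. On $[1,\Gamma^2]$ the left-hand sides increase, so there it suffices to check $t'=t$.

The copies will be placed by a deterministic version of random sampling. This is the potential method of Spencer \cite{SPE}; see \cite{PIN} for similar potentials on Hilbert spaces.

\begin{proposition}\label{select}$\ $\\
Let $\mathcal A$ be a finite set. In each round $i$ of a game, we are shown a probability space, centered Hilbert-valued variables $X_{i,\alpha}$ ($\alpha\in\mathcal A$) with $\|X_{i,\alpha}\|\le1$, and a variable $Y_i\ge0$. These may depend on the past in any way. We then pick a sample point. We can play so that, as long as $\sum_i\mathbf E\|X_{i,\alpha}\|^2\le1$ for all $\alpha$ and $\sum_i\mathbf EY_i\le1$, the values picked satisfy
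$$\max_\alpha\Big\|\sum_iX_{i,\alpha}\Big\|\le5+\log|\mathcal A|,\qquad\sum_iY_i\le4 .$$
\end{proposition}

\begin{proof}
The Hessian of $\phi(X)=\exp\sqrt{1+\|X\|^2}$ is bounded by $2\phi$. So Taylor's formula gives $\mathbf E\phi(X+X_{i,\alpha})\le\phi(X)\exp(3\mathbf E\|X_{i,\alpha}\|^2)$. In each round we may therefore pick a point which does not increase
$$\frac1{|\mathcal A|}\sum_\alpha\phi\Big(\sum_iX_{i,\alpha}\Big)\exp\Big(-3\sum_i\mathbf E\|X_{i,\alpha}\|^2\Big)+\sum_i(Y_i-\mathbf EY_i).$$
The initial value of this quantity is $e$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{devices}]$\ $\\
{\bf Step 1. The slots.} Put $t_0=-1$, $t_{n+1}=t_n+\ell(t_n)^2$ and $I_n=[t_n,t_{n+1})$, until the time $\Lambda^2$ is reached. A parameter with index $n$ is evaluated at $t_n$, with two adjustments that do not affect $\la$: we round $\varepsilon_n$ down to a power of $2$, and we put $\sigma_n=\Sigma\varepsilon_n^3$. The parameters are comparable at times $t,t'$ with $|t-t'|\le\tau(t)/2$, and in particular on consecutive intervals $I_n$.

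To $I_n$ we give $N_n=\lceil6\Phi_n\ell_n^2/\sigma_n\rceil$ slots, of size $\varepsilon_n$ and time $t_n+1$. By (\ref{P1}), $N_n\sigma_n\le7\Phi_n\ell_n^2$ and
$$\sum_nN_n\varepsilon_n^2\la\int_{-1}^{\Lambda^2}\frac{\Phi\tau}{\Gamma^2\varepsilon}\,\frac{dt}\tau\ll1 .$$
This proves (\ref{cost}).

The rule $\Theta=|B|^{-1}\1_B\mathbb S$ is a device of depth $0$, because $|v|\le C\Gamma^2\Lambda^{-4}$. We now assume the theorem for depth $m-1$ and fix a background $(c,U)$.

\medskip\noindent{\bf Step 2. The equations.} At time $t_n$, each slot $i$ of $I_n$ will be either left empty or given a point $x_i$ and a unit vector $e_i$. In the second case it receives a \emph{child}. This is the device of depth $m-1$ for the delays $(d_{i\nu})_\nu$, dilated to size $\varepsilon_n$ by the Navier--Stokes scaling, rotated so that $e_3$ becomes $e_i$, and placed in an $i$-box $B_i$ near $x_i$. We shall check that the boxes $B_i$ can be taken disjoint and inside $B$. By (\ref{P2}), each lies in its own slab $I_n\times\R^3$. We write $\Theta_i,v_i,\mathbb E_i$ for the fields of the child.

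Let $W^c(t,x)=W(t,x-ct)$ and $F^c(t,x)=F(t,x-ct)$, so that $W^c=\cL(F^c-N(c,W^c))$. For $t\le\Lambda^2$ we solve the following system for $y$ and $w$:
\begin{equation}\label{system}
\begin{gathered}
g=[y]_{\Gamma^{-2.1}}+[w]_\zeta,\qquad G=F^c+\1_B\big(N(U,W^c+g)-N(c,W^c)\big),\\
G^\flat=[G]_{\Gamma^{-3.2}},\qquad G^\sharp=G-G^\flat,\\
y=\cL\big(\1_{B^c}N(c,W^c)-G^\flat\big),\qquad w=-\cL G^\sharp+\sum_i\1_{B_i^c}v_i .
\end{gathered}
\end{equation}
The background of the child $i$ is $U_i=U+W^c+g$. Its constant part $c_i$ is the value of $c+W^c$ at the center of the bottom of $B_i$.

These backgrounds are admissible. Indeed, Duhamel's formula for $W$ on an interval of length $\tau/2$, together with (\ref{oseen}) and $|F|\la V^2$, shows that the oscillation of $W^c$ on $B_i$ is $\la\Gamma\varepsilon(V^2+V\tau^{-1/2})$. Since $\varepsilon\zeta=\Gamma^{-1.9}$, (\ref{P4}) gives $\varepsilon_n|c_i|\le\Gamma^{-1.3}$ and $\varepsilon_n|U_i-c_i|\le\Gamma^{-1.7}$.

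So (\ref{system}) has a unique bounded solution on $I_n$ as soon as the children of $I_n$ are chosen, and every child satisfies (D1). Also $|y|\le C\Lambda\Gamma^{-3.2}\le\Gamma^{-2.1}$, by Proposition \ref{flow} b).

\medskip\noindent{\bf Step 3. The choice of the children.} To a child $i$ of $I_n$ we associate the point stress $P_i=\sigma_n(e_i\otimes e_i)^\circ\delta_{x_i}$. Let $Z_0=Z_1=0$ and
$$\mu_n=\1_{I_n}(G^\sharp)^\circ+\sum_{i\text{ in }I_n}\big(\Theta_i^\circ-\delta_{t_n}P_i\big),\qquad Z_{n+2}=\int e^{(t_{n+2}-s)\Delta}\mu_n(s)\,ds .$$
The children of $I_n$ are meant to cancel $Z_n$, which is known at time $t_n$.

Write $|Z_n|\Id-Z_n=\sum_{j=1}^3\alpha_j\,f_j\otimes f_j$, with measurable unit vectors $f_j(x)$ and $0\le\alpha_j\le2|Z_n|$. Each slot of $I_n$ is one round of the game. In this round, the pair $(x_i,e_i)=(x,f_j(x))$ has probability $\alpha_j(x)dx/(N_n\sigma_n)$, and the remaining probability goes to leaving the slot empty. The measure
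$$\xi_n=Z_n+\sum_{i\text{ in }I_n}P_i$$
is then a sum of $N_n$ centered variables.

Let $\omega(t,x)=(|x|+\sqrt{t+1})/D$, and put
$$\langle f\rangle_n=\sup_x\ell_n^{-5}\iint_{I_n\times B(x,\ell_n)}|f|,\qquad|f|_n=\ell_n^{-2}\iint_{I_n\times\R^3}|f| .$$
We prove by induction on $n$ that
\begin{equation}\label{IH}
\begin{gathered}
\|Z_k\|_\infty\le H_k\ell_k^2,\quad\|Z_k\|_1\le\Phi_k\ell_k^2\quad(k\le n),\qquad\sum_{k\le n}\int e^{\omega(t_k,\cdot)}|Z_k|\le\Gamma^4,\\
\langle G^\sharp\rangle_k\le H_k,\quad|G^\sharp|_k\le\Phi_k\quad(k<n).
\end{gathered}
\end{equation}
This is trivial for $n=0$. We assume it for $n$, so the probabilities above are well defined up to $I_n$. For $t\in I_k$, let
$$w^{\rm old}(t)=-\sum_{j<k}e^{(t-t_j)\Delta}\mathbb P\Div\xi_j .$$
We claim that one strategy, fixed in advance, ensures the following up to the end of $I_n$:
\begin{itemize}
\item[(S1)] $\sum_{k\le n}\sum_{i\text{ in }I_k}\sigma_ke^{\omega(t_k,x_i)}\le24\,\Gamma^4$;
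\item[(S2)] a ball of radius $\ell_k$ contains $\la1$ of the points $x_i$ chosen for $I_k$;
\item[(S3)] $|w^{\rm old}|\la H\ell$ on $B$, and $\|w^{\rm old}(t)\|_2^2\la\kappa\Phi$.
\end{itemize}

We apply Proposition \ref{select}. For (S1) we take $Y_i=\sigma_ke^{\omega(t_k,x_i)}/(6\Gamma^4)$. It follows that $\omega(t_k,x_i)\le13\log\Gamma$, so all the children lie deep inside $B$. For (S2) we use the centered counts of the cubes of side $\ell_k$ which cover $B$. Their expectations and variances are $\la H\ell^5/\sigma=1$.

For (S3) we use the values of $w^{\rm old}$ on a grid of mesh $\Gamma^{-100}$ in $B$, and the fields $w^{\rm old}(t_k)\in L^2$. This suffices, because on each $I_k$ the field $w^{\rm old}$ solves the heat equation and is $\Gamma^{50}$-Lipschitz. By (\ref{oseen}) and (\ref{IH}), the rounds of $I_j$ contribute to these two kinds of variance at most
$$C\sigma_jH_j\ell_j^2(t-t_j)^{-5/2}\qquad\text{and}\qquad C\sigma_jN_j\sigma_j(t-t_j)^{-5/2}\le C\sigma_j\Phi_j\ell_j^2(t-t_j)^{-5/2}.$$
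Since $t-t_j\ge\ell_j^2$, the squares of the single increments are $\la$ the same quantities. The indices with $t-t_j\le\tau(t)/2$ give sums $\la\sigma H\ell^{-3}=H^2\ell^2$ and $\la\sigma\Phi\ell^{-3}=\kappa\Phi$. For the other indices, $t-t_j\ge\max(\tau(t),\tau_j)/3$. As $\sum_j\ell_j^2/\tau_j\la1$, (\ref{P5}) gives the same bounds for them. We normalize the variables by these bounds. Their number is polynomial in $\Gamma$, and the claim follows.

By (S2) and $\Gamma\varepsilon\ll\ell$, we can center the boxes $B_i$ of $I_k$ at distinct points of $3\Lambda\varepsilon_k\mathbb Z^3$, at distance $\la\Gamma\varepsilon_k$ from the points $x_i$. The boxes are then disjoint. We also record, from (\ref{P1}),
\begin{equation}\label{oldL1}
\|w^{\rm old}(t)\|_1\le C\sum_j\Phi_j\ell_j^2(t-t_j)^{-1/2}\la\Gamma^{0.35}.
\end{equation}

\medskip\noindent{\bf Step 4. The size of $G^\sharp$.} For $t\ge t_{k+2}$ we have $\cL\mu_k=e^{(t-t_{k+2})\Delta}\mathbb P\Div Z_{k+2}$. Hence, on $I_n$, $w=w^{\rm old}+w^{\rm new}$ with
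\begin{equation}\label{new}
w^{\rm new}=-\cL\big(\mu_{n-2}+\mu_{n-1}+\1_{I_n}G^\sharp\big)+\sum_{i\text{ in }I_n}\1_{B_i^c}v_i .
\end{equation}
All the sources in (\ref{new}) are at most $C\ell^2$ old, and $\|\Theta_i\|_{L^1}\la\sigma$. By (S2) and (\ref{IH}),
$$\langle w^{\rm new}\rangle_n\la\ell\big(\langle G^\sharp\rangle_n+H\big),\qquad|w^{\rm new}|_n\la\ell\big(|G^\sharp|_n+\Phi\big).$$
Let $\tilde w=\1_B[w]_\zeta$. Expanding $G$, we find
\begin{equation}\label{G}
|G|\le|F^c|+C\Gamma^{-3.4}+C\Gamma^{-1.7}\1_B|W^c|+C\big(\Gamma^{-1.3}+|W^c|+|\tilde w|\big)|\tilde w| .
\end{equation}
The same bound without the constant term holds for $|G^\sharp|=(|G|-\Gamma^{-3.2})_+$. Moreover $|\tilde w|^2\le2\zeta|w^{\rm new}|+4|w^{\rm old}|^2$. With (S3) and (\ref{oldL1}), we get
\begin{align*}
\langle G^\sharp\rangle_n&\la\sup_{I_n}\|F\|_\infty+\Gamma^{-1.7}V+(V+\zeta)\ell\big(\langle G^\sharp\rangle_n+H\big),\\
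|G^\sharp|_n&\la\sup_{I_n}\|F\|_1+\Gamma^{-0.7}+(V+\zeta)\ell\big(|G^\sharp|_n+\Phi\big)+\Gamma^{-0.95}+\sqrt{E\kappa\Phi}+\kappa\Phi .
\end{align*}
The argument applies equally to the earlier intervals. By (\ref{P2}) and (\ref{P3}),
\begin{equation}\label{better}
\langle G^\sharp\rangle_k\ll H_k,\qquad|G^\sharp|_k\ll\Phi_k,\qquad\langle\tilde w\rangle_k\la H_k\ell_k\qquad(k\le n).
\end{equation}

\medskip\noindent{\bf Step 5. The decay of $G^\sharp$.} In this step $t<t_{n+1}$. Let $M=|G^\sharp|+\sum_i|\Theta_i|$. Then $\iint M\la\Gamma^{1.35}$ by (\ref{P1}). Let $\cO_D$ be the restriction of $|\cO|$ to $\{\sqrt t+|x|\le D\}$. We have $|w|\le\cO_D*M+\Gamma^{-2.1}$.

Where $\omega\ge2$, we have $F^c=0$ and $|W^c|\la\Gamma^{-2}$. There (\ref{G}) shows that $G^\sharp$ vanishes unless $\cO_D*M\ge\Gamma^{-2.1}$. Hence
$$|G^\sharp|\le C\big(\Gamma^{-1.3}+|\tilde w|\big)\,\cO_D*M\qquad\text{where }\omega\ge2 .$$
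Fix a point $(s,x')$. We use $|\tilde w|\le\zeta$ on the interval $I_k$ that contains $s$ and on the next one, and (\ref{better}) on the later ones. Since $\int_s^{\Lambda^2}(\tau(t)(t-s))^{-1/2}dt\la1$,
$$\iint\cO_D(t-s,x-x')\big(\Gamma^{-1.3}+|\tilde w(t,x)|\big)\,dx\,dt\la D\Gamma^{-1.3}+\sup\big(\zeta\ell+H\ell\sqrt\tau\big)\ll1 .$$
The function $\omega$ changes by at most $1$ over the range of $\cO_D$. By Fubini's theorem and (S1),
$$\iint e^\omega|G^\sharp|\la\Gamma^{1.35}+\Gamma^{-1/100}\Big(\iint e^\omega|G^\sharp|+\Gamma^4\Big),$$
and therefore
\begin{equation}\label{weight}
\iint e^\omega|G^\sharp|\ll\Gamma^4 .
\end{equation}

We can now close the induction. For a child $i$ of $I_k$, (D1) gives $|\iint(\Theta_i^\circ-\delta_{t_k}P_i)|\la\Gamma^{-0.1}\sigma_k$. This measure lies within parabolic distance $\la\Gamma\varepsilon_k$ of $(t_k,x_i)$. So its contribution to $Z_{k+2}(x)$ is
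$$\la\big(\Gamma^{-0.1}+\Gamma\varepsilon_k/\ell_k\big)\,\sigma_k\ell_k^{-3}e^{-|x-x_i|/\ell_k}.$$
The first factor is $\ll1$. With (S1), (S2), (\ref{better}) and (\ref{weight}), all the inequalities (\ref{IH}) follow for $n+1$, with $\ll$ in place of $\le$. The construction therefore continues up to the time $\Lambda^2$.

\medskip\noindent{\bf Step 6. Conclusion.} We first check that $w$ is never truncated on $B$. By (S3), $|w^{\rm old}|\la H\ell$. In (\ref{new}), the terms with $G^\sharp$ are $\la\ell(H+(V+\zeta)\zeta)$, by (\ref{G}). Within distance $\ell$ of a given point there are $\la1$ children of the last three intervals, and each contributes at most $C\Gamma^{-1.95}/\varepsilon$, by (D1). The other children of these intervals contribute $\la\sigma\ell^{-4}=H\ell$, by (S2) and (\ref{oseen}). So do the point stresses in (\ref{new}), whose age is at least comparable to $\ell^2$. Thus $|w|\ll\zeta$, and $g=y+w$ on $B$.

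We define the new device by
\begin{equation}\label{Theta}
\Theta=\1_BN(U,W^c+g)+\sum_i\Theta_i=\1_BN(c,W^c)-F^c+G^\flat+G^\sharp+\sum_i\Theta_i .
\end{equation}
By (\ref{system}), its velocity on $B$ is $v=W^c+g+\sum_i\1_{B_i}v_i$. The boxes $B_i$ are disjoint, so (\ref{cocycle}) gives $\mathbb E=\sum_i\mathbb E_i$. Since $|W^c+g|\le\Gamma^3$, we obtain (\ref{tree}).

The decision times are the $t_n$, together with the starting times and the decision times of all possible children. Every choice depends only on the past, and (D2) follows from (\ref{system}) by Gr\"onwall's inequality.

It remains to check (D1). On the right of (\ref{Theta}), all terms other than $\1_BW^c\otimes W^c$ have $L^1$ norm $\la\Gamma^{1.8}$. By Proposition \ref{flow} a) and b), the integral of $|W^c|^2$ over $\{t<0\}$ and over $\{|x|\ge\Lambda\}$ is $\la\Gamma$. The first two inequalities of (D1) follow.

Let $(t,x)\notin B$ with $t>-1$, so that $\omega(t,x)\ge\Gamma^\delta$. The part of $\Theta$ in $\{\omega\le\Gamma^\delta/2\}$ contributes at most $C\Gamma^{2+\delta}\Lambda^{-4}$ to $v(t,x)$. The rest of $B$ contains no child. There $|N(c,W^c)|+|G^\flat|\le2\Gamma^{-3.2}$, which contributes at most $C\Lambda\Gamma^{-3.2}$. Finally, in this region $G^\sharp$ is bounded by $\Gamma^4$, and its integral is at most $\Gamma^4\exp(-\Gamma^\delta/2)$ by (\ref{weight}). Splitting the kernel at distance $\Gamma^{-10}$, we see that it contributes at most $C\Gamma^{-6}$. Hence $|v(t,x)|\le\Gamma^{-1.95}$.
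\end{proof}

\section{Two vortex rings that move apart}\label{rings}

We now prove Proposition \ref{flow} for $t\ge0$. The notation of the last proof is no longer in use. Let $(r,\theta,z)$ be cylindrical coordinates, $\xi=(r,z)$, $\Pi=\{r>0,z>0\}$ and $d\nu=r\,d\xi$. Put
$$L=\log\Gamma,\qquad t_0=\Gamma^{-2+2\delta},\qquad t_1=\Gamma^{-2\delta},\qquad s_0=\Gamma Lt_0 .$$
Let $\varphi$ be a smooth radial probability density supported in the unit disc. Let $\omega_0$ be odd in $z$, with
$$\omega_0(\xi)=\frac\Gamma{t_0}\,\varphi\Big(\frac{\xi-(1,s_0)}{\sqrt{t_0}}\Big)\quad\text{on }\Pi .$$
Let $u$ be the axisymmetric solution without swirl and without force whose vorticity at time $t_0$ is $\omega_0e_\theta$. It is global and smooth \cite{LAD,UY}. We take $W(t)=u(t_0+t)$.

Write the vorticity as $\Gamma\varrho\,e_\theta$, with $\varrho=r\eta$. Then
\begin{equation}\label{eta}
\partial_t\eta+u\cdot\nabla\eta=\Delta\eta+\frac2r\partial_r\eta .
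\end{equation}
The function $\eta$ is odd in $z$ and non-negative on $\Pi$, and $\int_\Pi\varrho\,d\xi\le1$. For convex $\Psi$ with $\Psi(0)=\Psi'(0)=0$,
\begin{equation}\label{casimir}
\frac d{dt}\int_\Pi\Psi(\eta)\,d\nu\le-\int_\Pi\Psi''(\eta)|\nabla\eta|^2\,d\nu .
\end{equation}

We recall the Biot--Savart law (see \cite{FS}). We have $ru_r=-\partial_z\psi$ and $ru_z=\partial_r\psi$, where
\begin{gather*}
\psi(\xi)=\frac\Gamma{2\pi}\int_\Pi(K-\bar K)\varrho(\xi')\,d\xi',\qquad K=\sqrt{rr'}\,f\Big(\frac{|\xi-\xi'|^2}{rr'}\Big),\\
f(s)=\int_0^\pi\frac{\cos\theta\,d\theta}{\sqrt{2-2\cos\theta+s}},
\end{gather*}
and $\bar K$ is obtained from $K$ by changing $z'$ into $-z'$. The function $f$ is positive and decreasing, and
\begin{equation}\label{f}
f(s)=\tfrac12\log_+\tfrac1s+O(1),\qquad f'(s)=-\frac{1+O(\sqrt s)}{2s},\qquad|f'(s)|\le C\min(s^{-1},s^{-5/2}).
\end{equation}
For a kernel $k$, write $\langle k\rangle=\iint_{\Pi\times\Pi}k\,\varrho(\xi)\varrho(\xi')\,d\xi\,d\xi'$. Let
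$$\cE=\langle K-\bar K\rangle=\frac{\|u\|_2^2}{2\Gamma^2},\qquad R^2=\int_\Pi r^2\varrho\,d\xi,\qquad J=\int_\Pi r^2z\varrho\,d\xi .$$
Then
\begin{gather}
\dot\cE=-4\pi\int_\Pi r^2\eta^2\,d\nu,\qquad\frac d{dt}R^2\le-\frac\Gamma\pi\langle|\partial_z\bar K|\rangle,\label{ER}\\
\dot J=\frac\Gamma{4\pi}\Big(\cE+3\langle|(z-z')\partial_zK|\rangle-3\langle(z+z')|\partial_z\bar K|\rangle\Big)=\frac1{2\pi\Gamma}\int_{\R^3}\big(u_z^2-\tfrac12u_r^2\big).\label{J}
\end{gather}
The first relation is the energy equality. In the second, $\langle\partial_zK\rangle=0$ by antisymmetry, and the viscous flux through $z=0$ has the right sign; this monotonicity appears for the Euler equations in \cite{CJ}. For the third, viscosity does not contribute, so $\dot J=\frac\Gamma{2\pi}\langle(r\partial_r-2z\partial_z)(K-\bar K)\rangle$. We symmetrize and use that $K$ and $\bar K$ are homogeneous of degree $1$. The last expression is obtained by integrating $u\cdot\nabla u=\curl u\times u+\nabla|u|^2/2$ against the divergence-free field $X=re_r-2ze_z$.

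\begin{proposition}\label{upper}$\ $\\
Parts a) and b) of Proposition \ref{flow} hold for $t\ge0$, and ${\rm tr}\,\mathbb S\le C\Gamma^2$.
\end{proposition}

\begin{proof}
Nash's iteration, based on (\ref{casimir}), gives for (\ref{eta}) the $L^1\to L^\infty$ and $L^2\to L^\infty$ bounds of the heat equation on $\R^3$, with constants independent of $u$ \cite{FS}. Poincar\'e's inequality on cubes of side $10h$, with averages taken over $\{r>h\}$, gives
$$\|\eta\|_2\le Ch\|\nabla\eta\|_2+Ch^{-7/2}\|r^2\eta\|_1 .$$
Since $R\le2$, we obtain $\frac d{dt}\|\eta\|_2^2\le-c\|\eta\|_2^{18/7}$, so $\|\eta\|_2\le C(t-t_0)^{-7/4}$. With the maximum principle, this yields
\begin{equation}\label{etasup}
\|\eta(t)\|_\infty\le C\min(t_0^{-1},t^{-3/2},t^{-5/2}).
\end{equation}
The inequality of Feng and \v Sver\'ak \cite{FS} reads $\|u\|_\infty\le C\Gamma\|r^2\eta\|_1^{1/4}\|\eta\|_1^{1/4}\|\eta\|_\infty^{1/2}$. Thus
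$$\|u(t)\|_\infty\le C\Gamma\min(\Gamma,t^{-3/4},t^{-5/4}),\qquad\int_{t_0}^\infty\|u\|_\infty\,dt\le C\Gamma .$$

We have $u=\mathbb Pb$, where $b=\Gamma e_z\int_r^\infty\varrho\,dr'$ and $\|b\|_1\le C\Gamma$. Hence $\|u\|_{L^{1,\infty}}\le C\Gamma$ and $\|u\|_2^2=\int u\cdot b\le C\Gamma\|u\|_\infty$. Also $\cE\le\cE(t_0)\le CL$. This proves a) and the bound on ${\rm tr}\,\mathbb S$.

For $t\ge\Gamma^2$, Duhamel's formula, split at time $t/2$, gives $\|u(t)\|_\infty\le C\Gamma t^{-3/2}+C\Gamma^2t^{-2}\le C\Gamma^{-2}$. For $t\le\Gamma^2$, we view the right-hand side of (\ref{eta}) as the Laplacian on $\R^4\times\R$. Comparison with exponentials of linear functions gives $|\eta|\le C\Gamma^2e^{-|x|/\Gamma}$. So the part of $b$ outside $\{|x|\le D/4\}$, cut off smoothly, has an exponentially small curl. The other part contributes at most $C\Gamma|x|^{-3}$ to $u(t,x)$ for $|x|\ge D/2$. This proves b).
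\end{proof}

The main point is that the rings keep their energy far longer than the initial viscous time $t_0$.

\begin{theorem}\label{persist}$\ $\\
Let $e_0=\delta\,2^{-1-2/\delta}$. If $\Gamma$ is large enough, then $\cE(t)\ge e_0L$ for $t_0\le t\le t_1$.
\end{theorem}

For thin rings of radius $R$, height $s\le R$ and core $\sqrt t$, one expects $\cE\approx R\log(s/\sqrt t)$. We shall show that the energy stays close to this value, which is nearly the largest possible, and that this keeps the vorticity concentrated. Energy is used in this way for a single inviscid ring in \cite{BCM}; see \cite{GS} for a single viscous ring.

\begin{proof}
Constants may depend on $\delta$. By (\ref{f}) and (\ref{J}), $\dot J\le\frac\Gamma{4\pi}(\cE+C_0)$ for an absolute constant $C_0$. Define
\begin{gather*}
s(t)=\min\Big(1,\ J(t_0)+\frac\Gamma{4\pi}\int_{t_0}^t(\cE+C_0)\Big),\qquad\gamma=\log\frac s{\sqrt t},\qquad\cD=R\gamma-\cE,\\
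q(\rho)=\big\langle r\,\1_{\{|\xi-\xi'|\le\rho\le\min(r,z)\}}\big\rangle,\qquad\mu=\frac{\log L}L+\frac1L\int_{\sqrt t}^s(R-q(\rho))\frac{d\rho}\rho,\\
m(A)=\sup_{\nu(S)\le A}\int_S\eta\,d\nu,\qquad\cN=\frac12\int_0^{Lt}m(A)^2\frac{dA}A,\qquad Y(t)=\sup_{[t_0,t]}\Big(\mu+\frac\cN L\Big).
\end{gather*}
Here $S$ runs over the subsets of $\Pi$, and $q\le\int_\Pi r\varrho\le R$. At time $t_0$ we have $\cE\ge\delta L$, $|\cD|\le C$ and $Y\le C\log L/L$.

Consider the largest interval $[t_0,t_*]\subset[t_0,t_1]$ on which $\cE\ge e_0L$ and $Y\le y_0$, where $y_0=y_0(\delta)$ is small. We shall improve both bounds, which gives $t_*=t_1$. On this interval, $s$ is comparable to $\min(1,\Gamma Lt)$ and $\delta L\le\gamma\le L$.

\medskip\noindent{\bf Step 1. Concentration.} By (\ref{f}),
$$K-\bar K\le\sqrt{rr'}\Big(C+\log_+\frac{\min(r,z)}{|\xi-\xi'|}\Big),$$
and the same holds with $\xi$ and $\xi'$ exchanged. Since $2\sqrt{rr'}\le r+r'$,
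\begin{equation}\label{Eq}
\cE\le C+\int_0^\infty q(\rho)\frac{d\rho}\rho,\qquad q(\rho)\le\min\big(R,\ C\Gamma^2\rho^2,\ R^2/\rho,\ \sqrt{J/\rho}\big).
\end{equation}
In particular $\cE\le RL+C$, so $R\ge e_0/2$.

By the definition of $\mu$, there are $\rho_1\le\Gamma^{\delta/3}\sqrt t$ and $\rho_2\ge\Gamma^{2\delta/3}\sqrt t$ with $q(\rho_i)\ge R-C\mu$. The first inequality gives $\int_\Pi r\varrho\ge R-C\mu$, hence $\int_\Pi(r-R)^2\varrho\le C\mu$. It also gives a disc $\cG$ of radius $\rho_1$ which carries a mass at least $1-C\mu$. The second shows that $\cG$ meets $\{z\ge\rho_2\}$. If $z_*$ is the height of the center of $\cG$, we conclude that
\begin{equation}\label{conc}
\int_{\Pi\setminus\cG}(1+r^2)\varrho\le C\mu,\qquad r=R+O(\mu)\ \text{ and }\ z=z_*(1+O(\mu))\ \text{ on }\cG .
\end{equation}

In (\ref{Eq}), the range $\rho\ge s$ contributes at most $C$. In the range $\rho\le\sqrt t$, the points with $r>3$ contribute at most $C\mu^2L+C$, by (\ref{conc}). For the points with $r\le3$ we apply Riesz's rearrangement inequality in the plane to $\varrho\1_{r\le4}$ and the kernel $\log_+(\sqrt t/|\xi-\xi'|)$. The rearranged function has mass at most $m(4\pi\rho^2)$ in the disc of radius $\rho$. By Newton's theorem for the logarithmic potential, these points contribute at most $C\cN+C$. Therefore
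\begin{equation}\label{coerc}
\mu L\le\cD+C(\cN+\mu^2L+\log L).
\end{equation}

\medskip\noindent{\bf Step 2. Dissipation.} Let
$$\cF=\frac1t+\int_\Pi\frac{|\nabla\eta|^2}{1+\eta}\,d\nu,\qquad\mathcal R=\cF\,Y\log\frac1Y,\qquad Q=\int_\cG\eta^2\,d\nu .$$
By (\ref{casimir}) with $\Psi''(\eta)=1/(1+\eta)$, we have $\int_{t_0}^{t_1}\cF\,dt\le CL$. We claim that
\begin{equation}\label{diss}
-\dot\cE\le4\pi R^2Q+C\mathcal R,\qquad\dot\cN\le\frac1{2t}-4\pi RQ+C\mathcal R .
\end{equation}

Let $g=\chi(r/\sqrt t)\sqrt r(\sqrt\eta-1)_+$, where the cut-off $\chi$ is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. In the plane, $\|g\|_2\le1$ and $\|\nabla g\|_2^2\le C\cF$. The Gagliardo--Nirenberg inequality $\|g\|_{2p+2}^{2p+2}\le(Cp)^p\|g\|_2^2\|\nabla g\|_2^{2p}$ gives
$$\int_{\{\eta\ge4,\ r\ge2\sqrt t\}}\varrho^{p+1}\,d\xi\le(Cp\cF)^p\qquad(p\ge1).$$
By (\ref{etasup}), the rest of $\Pi$ contributes at most $Ct^{-1/2}\le C\mathcal R$ to $\int r^2\eta^2d\nu$. We take $p=1$, and then $p=\log(1/\mu)$. By (\ref{conc}) and the inequalities of H\"older and Chebyshev,
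\begin{equation}\label{trud}
Q\le C\cF,\qquad\int_{\Pi\setminus\cG}r^2\eta^2d\nu+\int_{\cG\cap\{\eta>\lambda_*\}}\eta^2d\nu\le C\mathcal R,\qquad\lambda_*=C'\cF\log\frac1\mu,
\end{equation}
with $C'$ large enough. With (\ref{ER}), this proves the first inequality in (\ref{diss}).

For the second, let $S_\lambda=\{\eta>\lambda\}\subset\Pi$, and put
$$A_\lambda=\nu(S_\lambda),\qquad m_\lambda=\int_{S_\lambda}\eta\,d\nu,\qquad P_\lambda=\int_{\partial S_\lambda}r\,dl .$$
Define $A^\cG_\lambda$ and $m^\cG_\lambda$ in the same way from $S_\lambda\cap\cG$. We use the classical computation of parabolic symmetrization \cite{BAN}, noting that $\eta$ is analytic in space for $t>t_0$. By (\ref{casimir}), the coarea formula and the Cauchy--Schwarz inequality,
$$(\partial_tm)(A_\lambda)\le-\int_{\partial S_\lambda}|\nabla\eta|\,r\,dl\le-\frac{P_\lambda^2}{|\partial_\lambda A_\lambda|}.$$
As $A_\lambda\le1/\lambda$, it follows that
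\begin{equation}\label{Ndot}
\dot\cN\le\frac1{2t}-\int_{1/(Lt)}^\infty\frac{m_\lambda}{A_\lambda}P_\lambda^2\,d\lambda .
\end{equation}

Cut $S_\lambda$ along a line $r=R-O(\mu)$ to the left of $\cG$, chosen so that the section has length at most $CA_\lambda/\mu$. The planar isoperimetric inequality for the part to the right of this line gives
$$P_\lambda^2\ge(1-C\mu)\,4\pi RA^\cG_\lambda-C\mu^{-1}A_\lambda\lambda^{-1/2}.$$
By (\ref{etasup}), the last term contributes at most $C\mu^{-1}t^{-3/4}\le C\mathcal R$ to (\ref{Ndot}). Moreover,
$$\frac{m_\lambda}{A_\lambda}A_\lambda^\cG\ge m_\lambda^\cG-\frac{m^\cG_\lambda}{A_\lambda}(A_\lambda-A_\lambda^\cG)\ge m^\cG_\lambda-\lambda_*(A_\lambda-A^\cG_\lambda)-\int_{S_\lambda\cap\cG\cap\{\eta>\lambda_*\}}\eta\,d\nu .$$
We integrate in $\lambda$. By (\ref{conc}) and (\ref{trud}), the last two terms give at most $C\mathcal R$. The first gives at least $Q-1/(Lt)$. This proves (\ref{diss}).

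\medskip\noindent{\bf Step 3. Conclusion.} We have $m(A)\le\min(1,C\Gamma^2A,C\mu+\sqrt{AQ})$. So $\cN\le C\mu^2L+C\log L$ whenever $4\pi RQ\le1/t$. At all other times, $\dot\cN\le C\mathcal R$ by (\ref{diss}). Hence
\begin{equation}\label{Nb}
\cN\le C\Big(\log L+LY^2+\int_{t_0}^t\mathcal R\Big).
\end{equation}

Since $\dot R\le0$, (\ref{diss}) also gives
$$\frac d{dt}(\cD+R\cN)\le\dot R\gamma+R\frac{\dot s}s+C\mathcal R .$$
Once $s=1$, the first two terms on the right are non-positive. While $s<1$, (\ref{conc}) gives $R^2z_*\le(1+C\mu)J\le(1+C\mu)s$. We keep only $\cG\times\cG$ in (\ref{ER}) and use (\ref{f}). This gives
$$\dot R\le-(1-C\mu-Cs)\frac{\Gamma R^2}{4\pi s}.$$
By (\ref{coerc}), $-\cD\le CLY$. Thus
$$\dot R\gamma+R\frac{\dot s}s\le\frac{\Gamma R}{4\pi s}\big(C(\mu+s)L-\cD+C_0\big)\le C\,\frac{Y+s}t .$$
The integral of $s/t$ over $\{s<1\}$ is bounded, so $\cD\le C\log L+C\int_{t_0}^t\mathcal R$. We combine this with (\ref{coerc}) and (\ref{Nb}), and absorb $Y^2$ by taking $y_0$ small:
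$$Y(t)\le C\frac{\log L}L+\frac CL\int_{t_0}^t\cF\,Y\log\frac1Y .$$
Since $\int\cF\le CL$, Osgood's lemma gives $Y\le L^{-c}$ for some $c=c(\delta)>0$.

It follows that $\cD$, $\cN$ and $\int\mathcal R$ are $o(L)$ as $\Gamma\to\infty$, and that $R\le\cE/(\delta L)+o(1)$. By (\ref{diss}), $\dot\cE\ge-R/(2t)+R\dot\cN-C\mathcal R$. Hence
$$\cE(t')\ge\tfrac12\cE(t)-o(L)\qquad\text{for }t\le t'\le\min(\Gamma^\delta t,t_*).$$
At most $2/\delta$ such steps cover $[t_0,t_*]$. So $\cE\ge2e_0L-o(L)$, and both bounds are improved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flow} d)]
The form of $\mathbb S$ follows from axial symmetry, and (\ref{J}) gives $\Sigma=2\pi\Gamma\,(J(t_0+\Lambda^2)-J(t_0))$. By (\ref{f}), $|\partial_z\bar K|\le C(rr')^2(z+z')^{-4}$. We split the negative term of (\ref{J}) at $z+z'=h$, and we use (\ref{ER}) on the part where $z+z'\le h$. Its integral in time is then at most $Ch+C\Gamma\Lambda^2h^{-3}$, which is $\la\Gamma^{3/4}$ for $h=\Gamma^{3/4}$. By Theorem \ref{persist}, the term with $\cE$ contributes at least $\Gamma^{1-2\delta}$. Hence $\Sigma\ge\Gamma^{2-2\delta}$.
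\end{proof}

\section*{Appendix: creation of the rings.}

It remains to prove Proposition \ref{flow} for $t\le0$, with $\curl W(0)=\omega_0e_\theta$. We shrink a wide, slow pair of rings until it becomes $\omega_0$. The force is then reduced by one step of convex integration, with the gluing of Isett \cite{ISE} and the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}. Only a fixed finite number of derivatives is used. We write $\mathbb T_h=\{|r-1|\le5h,\ |z|\le5h\}$, and $X=re_r-2ze_z$ as before.

\begin{proposition}\label{antidiv}$\ $\\
Let $h\le1/10$. Let $f=f_re_r+f_ze_z$ be axisymmetric and supported in $\mathbb T_h$, with $f_r$ even and $f_z$ odd in $z$. Assume that $|\nabla^jf|\la Ah^{-1-j}$ and $|\int f\cdot X|\la Ah^2$. Then $f=\Div S$, where $S$ is symmetric, linear in $f$ and supported in $\mathbb T_h$, and $|\nabla^jS|\la Ah^{-j}$.
\end{proposition}

\begin{proof}
We have to solve
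$$\partial_r(rS_{rr})+\partial_z(rS_{rz})=rf_r+S_{\theta\theta},\qquad\partial_r(rS_{rz})+\partial_z(rS_{zz})=rf_z .$$
Since $X=e_r+O(h)$ on $\mathbb T_h$, we have $|\iint rf_r\,dr\,dz|\la Ah^2$. Take for $S_{\theta\theta}$ an even bump function which makes the integral of $rf_r+S_{\theta\theta}$ vanish. Two one-dimensional integrations solve the first equation, with compact supports and with $S_{rz}$ odd in $z$. By oddness, an integration in $z$ then solves the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flow} for $t\le0$]$\ $\\
{\bf Gluing.} Let $h_k=2^{n-k}s_0$ for $-1\le k\le n$, where $n$ is such that $1/20<h_{-1}\le1/10$. Put $\omega^{(-1)}=0$ and, for $k\ge0$,
$$\omega^{(k)}(\xi)=\Big(\frac{s_0}{h_k}\Big)^3\omega_0\Big((1,0)+\frac{s_0}{h_k}\big(\xi-(1,0)\big)\Big).$$
This vorticity is supported within distance $2h_k$ of the circle $\{r=1,z=0\}$, and $|\nabla^j\omega^{(k)}|\la h_k^{-3-j}$. The integral $\iint z\omega^{(k)}d\xi\la1$ is the same for all $k\ge0$.

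Let $T_n=0$ and $T_{k+1}-T_k=\Gamma^{-C_1\delta}h_k^3$, with $C_1$ a large absolute constant. Let $v_k$ be the Euler solution with vorticity $\omega^{(k)}e_\theta$ at time $T_k$. We apply the local theory in H\"older spaces \cite{CHE} at the scale $h_k$. It shows that $v_k$ exists on the intervals adjacent to $T_k$, that its vorticity stays within distance $3h_k$ of the circle, and that $|\partial_t^i\nabla^jv_k|\la h_k^{-2-j-3i}$. If $\omega$ is its azimuthal vorticity, then $v_k=\mathbb Pb_k$, where $b_k=e_r\int_{-\infty}^z\omega\,dz'$ is supported in $\mathbb T_{h_k}$. Therefore
$$\|v_k\|_2^2\la h_k^{-2},\qquad\|v_k\|_{L^{1,\infty}}\la1,\qquad|v_k(x)|\la|x|^{-3}\ \text{ for }|x|\ge3 .$$

We now work on $[T_k,T_{k+1}]$ and write $h=h_k$. There $\tau\la h^3\la\tau$. Let $\chi(t)$ go from $1$ to $0$ in the middle third of the interval, and put
$$\bar W=\chi v_k+(1-\chi)v_{k+1},\qquad d=v_k-v_{k+1}.$$
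Up to a gradient, $\partial_t\bar W+\bar W\cdot\nabla\bar W$ equals
$$f=\chi'(b_k-b_{k+1})-\chi(1-\chi)\curl d\times d .$$
The computation that gave (\ref{J}) shows that $\int(\curl d\times d)\cdot X$ and $\frac d{dt}\int b_k\cdot X$ are $\la h^{-2}$ in absolute value. At time $T_k$, $\int b_k\cdot X=-2\pi\iint r^2z\omega^{(k)}d\xi$, which differs from $-2\pi\iint z\omega_0\,d\xi$ by $\la h$. Hence $|\int f\cdot X|\la h^{-2}$.

By Proposition \ref{antidiv}, $f=\Div S$ with $|\partial_t^i\nabla^jS|\la h^{-4-j-3i}$ for $i\le1$. The tensor $S$ vanishes outside the middle third. In the same way, $\Delta\bar W=\Div S'$ with $S'$ supported in $\mathbb T_h$ and $|S'|\la h^{-3}$.

\medskip\noindent{\bf Mikado flows.} We recall from \cite{DS} that there are finitely many vectors $\xi_j\in\mathbb Z^3$ and smooth functions $\gamma_j$ with $\sum_j\gamma_j(M)^2\xi_j\otimes\xi_j=M$ for symmetric $M$ near $\Id$. There are also smooth periodic functions $\phi_j$ with disjoint supports, mean $0$ and mean square $1$, such that $\xi_j\cdot\nabla\phi_j=0$. Write $\phi_j\xi_j=\curl\Psi_j$, with $\Psi_j$ periodic and of mean zero.

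Let $\Xi$ be the inverse flow of $\bar W$ from time $T_k$. If $C_1$ is large, $\nabla\Xi$ is close to $\Id$. Let $\vartheta$ be a cut-off at the scales of $S$, equal to $1$ on its support and supported in $(T_k,T_{k+1})\times\mathbb T_{1.2h}$. Choose a number $\mathcal K\la h^{-4}$ such that $S/\mathcal K$ is small. With $\lambda=h^{-3/2}$, put
$$a_j=\vartheta\sqrt{\mathcal K}\,\gamma_j\big(\nabla\Xi(\Id-S/\mathcal K)\nabla\Xi^T\big),\qquad\mathcal A=\lambda^{-1}\sum_ja_j\nabla\Xi^T\Psi_j(\lambda\Xi).$$
Integrations by parts show that $\int\mathcal A\,dx$ and its time derivative are $\la h^{10}$. Let $\beta$ be a fixed bump function of integral $1$ in the unit ball, and set
$$w=\curl\Big(\mathcal A-\beta\int\mathcal A\,dx\Big),\qquad W=\bar W+w .$$
Then $\int w=\int x\times w=0$, and $W$ satisfies a) and b). The principal part of $w$ is $w_0=\sum_ja_j\phi_j(\lambda\Xi)(\nabla\Xi)^{-1}\xi_j$. The mean of $w_0\otimes w_0$ in the fast variable is $\vartheta^2\mathcal K\Id-S$.

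Up to a gradient, $\partial_tW+W\cdot\nabla W-\Delta W=\Div F_1+f_2$, where
\begin{align*}
F_1&=w\otimes w-w_0\otimes w_0-\nabla w-\nabla w^T-S',\\
f_2&=(\partial_t+\bar W\cdot\nabla)w+w\cdot\nabla\bar W+\Div(w_0\otimes w_0-\vartheta^2\mathcal K\Id+S).
\end{align*}
We have $|F_1|\la h^{-7/2}$ on $\mathbb T_{1.2h}$, and $|F_1|\la1$ elsewhere.

In $f_2$, no derivative produces a factor $\lambda$, because $\Xi$ is transported by $\bar W$ and $\xi_j\cdot\nabla\phi_j=0$. So, apart from terms with $\beta$, which are $\la1$, $f_2$ is a rapidly convergent sum of terms $b\,e^{i\lambda l\cdot\Xi}$ with $l\ne0$ and $|\nabla^jb|\la h^{-5-j}$. With $p=\nabla(l\cdot\Xi)$, such a term is the divergence of
$$\frac{e^{i\lambda l\cdot\Xi}}{i\lambda|p|^2}\big(b\otimes p+p\otimes b-(b\cdot p)\Id\big),$$
up to a term of the same form which is smaller by a factor $\la(\lambda h)^{-1}=h^{1/2}$. After ten iterations, $f_2=\Div F_2+f_3$, where $F_2$ is symmetric and supported in $\mathbb T_{1.2h}$, $|F_2|\la h^{-7/2}$ and $|f_3|\la1$.

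The field $f_3$ is supported in $\{|x|\le2\}$, and $\int f_3=\int x\times f_3=0$. By \cite{IO}, such a field is the divergence of a symmetric tensor $F_3$ supported in $\{|x|\le3\}$, with $\|F_3\|_\infty\le C\|f_3\|_\infty$. The tensor $F=F_1+F_2+F_3$ satisfies $\|F(t)\|_\infty\la h^{-7/2}$ and $\|F(t)\|_1\la h^{-3/2}$, which is c).

Finally, $W=v_k$ near each $T_k$. So the pieces fit together, $W$ extends by $0$ to $t\le T_{-1}$, and its vorticity at time $0$ is $\omega_0e_\theta$.
\end{proof}

\end{document}
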